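\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\aid}{\mathfrak{a}}
\newcommand{\cid}{\mathfrak{c}}
\newcommand{\did}{\mathfrak{d}}
\newcommand{\eid}{\mathfrak{e}}
\newcommand{\pid}{\mathfrak{p}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\PSI}{\underline{\psi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dnm}{dnm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\SL}{SL}
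\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Duffin--Schaeffer conjecture for $\SL_n$]{The Duffin--Schaeffer conjecture for special linear groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Duffin--Schaeffer conjecture, now a theorem, decides when almost every real number can be approximated by reduced fractions with an error that is an arbitrary function of the denominator.

Lang asked for a metric theory of approximation on homogeneous varieties. For $\SL_n$ with $n\geq3$, the results in the literature require monotonicity, and their divergence condition is stronger by a power than the expected one.

We prove the analogue of the Duffin--Schaeffer conjecture for $\SL_n$, for every $n\geq 3$ and over every number field, together with an asymptotic formula for the number of solutions. One consequence is that $\SL_n(\Z[1/p])$ has the optimal Diophantine exponent in $\SL_n(\R)$.
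\end{abstract}

\maketitle

The following statement was conjectured by Duffin and Schaeffer (\cite{DS}) in 1941, and proved by Koukoulopoulos and Maynard.

\begin{theorem*}[Theorem 1, \cite{KM}]
Let $\psi:\N\to\R_{\geq0}$ be such that $\sum_q\psi(q)\varphi(q)/q$ diverges. Then for almost all $x\in\R$, infinitely many reduced fractions $a/q$ satisfy $|x-a/q|\leq\psi(q)/q$.
\end{theorem*}

The version in $\R^k$ for $k\geq2$ is due to Pollington and Vaughan (\cite{PV}), and the number of solutions was estimated in \cite{ABH} and \cite{KMY}. Palmer (\cite{Palmer}) formulated the problem over a number field $K$, with ideals as denominators and one approximating function for each infinite place. He proved the statement under an additional hypothesis of the kind used by Duffin and Schaeffer.

All of these results concern the additive group. In 1965, Lang (\cite[p.~189]{Lang}) asked for theorems of Khinchin's type on homogeneous varieties, where the approximating points must lie on the variety. Ghosh, Gorodnik and Nevo (\cite{GGN14}) developed such a theory for semisimple groups. Their method depends on the spectral gap of Hecke operators, and for $\SL_n$ with $n\geq 3$ that gap is too small to give the expected answer.

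Here we solve the problem for these groups, in Palmer's formulation and with no monotonicity assumption. Over $\Q$, the criterion reads as follows.

\begin{theorem*}
Let $n\geq3$, and let $\psi:\N\to\R_{\geq0}$ be any function. Consider the set of $g\in\SL_n(\R)$ for which
\begin{equation}\label{eq:overQ}
\left\|g-\frac Mq\right\|\leq\frac{\psi(q)}q,\qquad \det M=q^n
\end{equation}
has infinitely many solutions in $q\in\N$ and integer matrices $M$ with coprime entries. This set is null if the series
\[
\sum_{q\in\N}\frac{\psi(q)^{n^2-1}}{q^{n-2}\varphi(q)}
\]
converges, and has full measure if it diverges.
\end{theorem*}

In \S\ref{sec:setup} we review earlier work and state the general result (Theorem \ref{thm:main}). In \S\ref{sec:local} we bound volumes of conjugacy classes over local fields, and in \S\ref{sec:class} we use those bounds to count the rational points of a class. Summing over classes in \S\ref{sec:overlap} gives an overlap estimate which loses only a constant factor (Lemma \ref{lem:overlap}). In \S\ref{sec:mainproof} we remove that factor on average and finish the proof.

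\emph{Notation.} Implied constants, and constants written $C,C_0,C_1,\dots$, depend only on $n$ and $K$ unless we say otherwise. We write $\tau(\aid)$ for the number of divisors of an ideal $\aid$, and we put $h=n(n-1)/2$.

\tableofcontents

\section{Setup and main result}\label{sec:setup}

Let $K$ be a number field, $\OK_K$ its ring of integers, $I_K$ the set of non-zero ideals of $\OK_K$, and $\Sigma$ the set of infinite places. For a tuple $r=(r_v)_{v\in\Sigma}$ of radii, put $|r|=\prod_v r_v^{[K_v:\R]}$. We write
\[
G_v=\SL_n(K_v),\qquad G=\prod_{v\in\Sigma}G_v,\qquad\Gamma=\SL_n(\OK_K),
\]
and embed $\SL_n(K)$ diagonally in $G$.

\subsection{Existing results}
The closest earlier result applies to every simply connected almost simple group. In our situation it takes the following form, where $H$ is the usual height and $\mathfrak q$ is an integrability exponent of the automorphic spectrum.

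\begin{theorem}[Theorem 1.5, \cite{GGN14}]
Let $\PSI=(\psi_v)_{v\in\Sigma}$ be non-increasing functions with values in $(0,1]$. Suppose that for some bounded $\Omega\subset G$ and some $\alpha>\frac{\mathfrak q}2(n^2-1)$ we have
\[
\sum_{\gamma\in\SL_n(K)\cap\Omega}|\PSI(H(\gamma))|^{\alpha}=\infty.
\]
Then for almost all $g\in G$, infinitely many $\gamma\in\SL_n(K)$ lie within $\psi_v(H(\gamma))$ of $g$ at every $v\in\Sigma$.
\end{theorem}

The Borel--Cantelli lemma suggests the exponent $\alpha=n^2-1$. However, already for $K=\Q$ the Eisenstein spectrum forces $\mathfrak q\geq2(n-1)$ (see \cite{COU} and \cite{JK}). Asymptotic formulae for the number of solutions are proved in \cite{GGN22}, in a range which is also governed by the spectral gap.

Jana and Kamber (\cite{JK}) went beyond the spectral gap for the action of $\SL_n(\Z[1/p])$ on $\SL_n(\R)/\mathrm{SO}_n(\R)$. They showed that the generic Diophantine exponent is optimal for $n\leq 3$, is within a factor $1+O(1/n)$ of optimal in general, and is optimal under Sarnak's density hypothesis. They left open the corresponding problem for $\SL_n(\R)$ itself.

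\subsection{Diophantine approximation in special linear groups}
Let $\lambda$ be the Haar measure on $G$ with $\lambda(\Gamma\backslash G)=1$. Give each $G_v$ the left-invariant Riemannian metric defined by the Hilbert--Schmidt norm. Let $B_v(t)$ be the closed ball of radius $t$ about the identity, and let $B(r)=\prod_vB_v(r_v)$. For bounded radii we have $\lambda(B(r))\asymp|r|^{n^2-1}$.

The \emph{denominator} of $\gamma\in\SL_n(K)$ is the ideal
\[
\dnm\gamma=\{a\in\OK_K: a\gamma\in M_n(\OK_K)\}.
\]
The set $S(\n)$ of elements with denominator $\n$ is invariant under left and right multiplication by $\Gamma$. The role of Euler's function is played by $\Phi(\n)=\#(\Gamma\backslash S(\n))$, which satisfies
\begin{equation}\label{eq:Phi}
\Phi(\n)\asymp\Nm(\n)^{n(n-1)}\prod_{\pid\mid\n}\left(1+\frac1{\Nm(\pid)}\right)\qquad(n\geq3).
\end{equation}
To see this, note that $\gamma\mapsto\gamma^{-1}\OK_K^n$ identifies $\Gamma\backslash\SL_n(K)$ with the set of lattices $L\subset K^n$ with $\bigwedge^nL=\OK_K$. Hence $\Phi$ is multiplicative, and $\Phi(\pid^e)=b(ne)-b(ne-n)$, where $q=\Nm(\pid)$ and
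\begin{equation}\label{eq:sublattices}
b(k)=q^{(n-1)k}\prod_{i=1}^{n-1}\frac{1-q^{-k-i}}{1-q^{-i}}\leq4q^{(n-1)k}
\end{equation}
is the number of sublattices, or of overlattices, of index $q^k$ of a lattice in $K_\pid^n$.

For each $v\in\Sigma$, let $\psi_v:I_K\to[0,1]$ be an arbitrary function, and write $\PSI=(\psi_v)_{v\in\Sigma}$. Following \cite{Palmer}, we call $\gamma\in\SL_n(K)$ a \emph{$\PSI$-good approximation} to $g\in G$ if
\[
\dist(g_v,\gamma)\leq\psi_v(\dnm\gamma)\quad\text{for all }v\in\Sigma.
\]
Let $\mathcal N(g,X)$ be the number of such $\gamma$ with $\Nm(\dnm\gamma)\leq X$, and put
\[
\Psi(\n)=\lambda(B(\PSI(\n))),\qquad W(X)=\sum_{\Nm(\n)\leq X}\Phi(\n)\Psi(\n).
\]

\begin{theorem}\label{thm:main}
Let $n\geq3$. If $\sum_{\n\in I_K}\Phi(\n)\Psi(\n)$ converges, then almost every $g\in G$ has only finitely many $\PSI$-good approximations. If it diverges, then almost every $g\in G$ has infinitely many, and
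\[
\mathcal N(g,X)=W(X)+O_{g,\PSI}\left(W(X)^{1-c}\right)\quad\text{as }X\to\infty,
\]
where $c>0$ depends only on $n$ and $K$.
\end{theorem}

Since $\PSI$ may vanish, the denominators can be restricted to any set of ideals. We record two consequences for $K=\Q$.

\begin{corollary}\label{cor:Q}
The theorem stated for \eqref{eq:overQ} holds. Moreover, for $0<s<n^2-1$, the Hausdorff $s$-measure of the set in that theorem is zero or infinite according as $\sum_q\Phi(q)(\psi(q)/q)^s$ converges or diverges.
\end{corollary}

\begin{corollary}\label{cor:p}
Let $n\geq3$ and let $p$ be prime. For almost every $g\in\SL_n(\R)$ and all large $k$, there is $\gamma\in\SL_n(\Z[1/p])$ with denominator $p^k$ and
\[
\dist(g,\gamma)\leq k^{C}p^{-kn/(n+1)}.
\]
The exponent $n/(n+1)$ cannot be increased.
\end{corollary}

\textbf{Note.} We make no claim for $n=2$. The principle that a count of group elements near the identity can replace temperedness goes back to Sarnak and Xue (\cite{SarnakXue}). For Theorem \ref{thm:main} we need such a count for two unrelated denominators, and we cannot afford to lose even a logarithm.

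\section{Volumes of conjugacy classes}\label{sec:local}

Let $v$ be any place of $K$. We write $\|\cdot\|$ for the usual absolute value on $K_v$, for the Euclidean or maximum norm on $K_v^n$ (as $v$ is infinite or finite), and for the operator norm. We write $|\cdot|$ for the normalised absolute value, which differs from $\|\cdot\|$ only in being its square when $v$ is complex. If $v=\pid$ is finite, then $\OK$ is the valuation ring, it has measure $1$, and $q=\Nm(\pid)$.

Let $\theta\in M_n(K_v)$ have centraliser $\zz\subset M_n(K_v)$. Its conjugacy class $\CC(\theta)\cong\GL_n(K_v)/\zz^\times$ carries the invariant symplectic form given by $\tr(\theta[X,X'])$ on $M_n/\zz$. We denote the Pfaffian volume form, and also the resulting measure, by $\mu_\theta$.

Write the invariant factors of $\theta$ as $\prod_{j\geq i}g_j$ for $1\le i\le n$, with $g_j$ monic of degree $k_j\geq0$. The characteristic polynomial is $\prod_jg_j^j$, and the dimension of the class is
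\begin{equation}\label{eq:dim}
2D=n^2-\sum_jj^2k_j.
\end{equation}
We call $(k_j)$ the \emph{type} of $\theta$, and we call $\theta$ \emph{cyclic} if $k_1=n$. Cyclic classes have $D=h$, and all others have $D\leq h-1$.

For regular semisimple classes over a fixed field, the boundedness in the next lemma is due to Harish-Chandra (see \cite{HC}). Bounds that are uniform in $\pid$ can be found in \cite{CGH} and \cite{Yun}. We need every class, and we need the constant to be close to $1$.

\begin{lemma}\label{lem:volume}
Let $m(\theta)=\mu_\theta\{Y\in\CC(\theta):\|Y\|\leq1\}$. Then $m(\theta)\ll1$ uniformly in $\theta$. If $v$ is finite, then $m(\theta)\leq1+O(1/q)$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $g$ be the minimal polynomial of $\theta$, of degree $k$. Let $\theta'$ be a matrix of size $n-k$ having the remaining invariant factors.

Let $\YY$ be the set of pairs $(Y,\xi)\in\CC(\theta)\times K_v^n$ such that $\xi$ has annihilator $(g)$ when $t$ acts by $Y$. For each $Y$, almost every $\xi$ has this property, and then $K_v[Y]\xi$ is a direct summand of the $K_v[t]$-module $K_v^n$. So $\GL_n$ acts transitively on $\YY$.

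The vectors $\xi,Y\xi,\dots,Y^{k-1}\xi$ define a partial flag, and this gives an equivariant map $\YY\to\GL_n/P$ for a parabolic subgroup $P$. The fibre $\YY_0$ over the standard flag consists of the pairs
\[
\xi=b_0e_1,\qquad Y=\begin{pmatrix}H&HN-NY'\\0&Y'\end{pmatrix}.
\]
Here $b_0\neq0$, $Y'\in\CC(\theta')$, and $N$ is any $k\times(n-k)$ matrix. The $k\times k$ matrix $H$ has characteristic polynomial $g$, has non-zero subdiagonal entries $b_l=H_{l+1,l}$, and vanishes below the subdiagonal.

We claim that $b_0,\dots,b_{k-1}$, the matrix $Y'$, and the entries $Y_{ij}$ with $2\leq i\leq k$ and $i\leq j\leq n$ form a system of free coordinates on $\YY_0$. Indeed, $\det(t-H)$ is affine in the first row of $H$. The cofactor of the $l$th entry of that row is $\pm b_1\cdots b_{l-1}$ times a monic polynomial of degree $k-l$, so exactly one first row gives $g$. Next, row $l+1$ of $HN-NY'$ is $b_l$ times row $l$ of $N$, plus terms involving later rows of $N$. Hence rows $2,\dots,k$ of $HN-NY'$ are arbitrary, and the matrices $N$ for which they vanish form a space of dimension $n-k$. This space contains the solutions of $HN=NY'$. Those also form a space of dimension $n-k$, because $g(Y')=0$. So the first row is determined by the others, and the claim follows.

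Consider the volume form
\[
\omega=b_0^{n-1}db_0\,\prod_{l=1}^{k-1}\frac{db_l}{b_l}\,\prod_{i,j}dY_{ij}\;\mu_{\theta'}
\]
on $\YY_0$. Let $\Delta(p)$ be the determinant of $p\in P$ on the Lie algebra of the unipotent radical of $P$. For $p=\operatorname{diag}(a_1,\dots,a_k,p')$, the first row contributes the factor $a_1^n/\det p$ to $\Delta(p)$. It follows that $p$ multiplies $\omega$ by $\det(p)\Delta(p)$. The unipotent radical preserves $\omega$, since its Jacobian at a given point is a nowhere vanishing polynomial on an affine space. Therefore $\omega$ induces a volume form on $\YY=\GL_n\times_P\YY_0$ which transforms by $\det$. The form $\mu_\theta\,d\xi$ also transforms by $\det$, so the two differ by a constant $\kappa$.

To determine $\kappa$, evaluate both forms at $(\theta_0,e_1)$, where $\theta_0$ is the rational canonical form of $\theta$. For a fixed type, the tuples $(g_j)$ form an affine space over $\Q$. The tangent spaces at $(\theta_0,e_1)$ form a vector bundle over it, since $D$ is constant. Both forms are regular and nowhere vanishing in $(g_j)$, also over an algebraic closure. So $\kappa$ is a non-zero rational number depending only on the type. In particular $|\kappa|\asymp1$, and $|\kappa|=1$ outside a fixed finite set of places.

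Now integrate over the region $\|Y\|\leq1$, $\|\xi\|\leq1$. This region is invariant under the maximal compact subgroup, which acts transitively on $\GL_n/P$. The volume of $\GL_n/P$ is bounded, and for finite $v$ it is $1+O(1/q)$, by counting points over $\F_q$. We obtain
\begin{equation}\label{eq:induction}
m(\theta)\leq C_v\,m(\theta')\int_{\|b_l\|\leq1}V(b_1,\dots,b_{k-1})\prod_{l=1}^{k-1}\frac{db_l}{|b_l|},
\end{equation}
where $C_v\ll1$, and $C_v=1+O(1/q)$ for finite $v$. Here $V$ is the measure of the set of tuples $(Y_{ij})$ which occur with the given $b_l$ and with $\|Y\|\leq1$.

If $k=1$ we are done. Otherwise, let $\beta=\|b_l\|$ be the least of $\|b_1\|,\dots,\|b_{k-1}\|$. Replacing $b_l$ by $0$ changes the coefficients of $\det(t-H)$ by $O(\beta)$. So every eigenvalue $\alpha$ of the lower right block of $H$ of size $k-l$ satisfies $\|g(\alpha)\|\ll\beta$, and lies within $O(\beta^{1/n})$ of a root of $g$. The trace $Y_{l+1,l+1}+\dots+Y_{kk}$ of this block is thus confined to $O(1)$ discs of radius $O(\beta^{1/n})$. This trace is a sum of free coordinates, so $V\ll\beta^{1/n}$ and the integral in \eqref{eq:induction} is bounded.

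For finite $v$ we have $V\leq1$, and the discs have radius $\beta^{1/n}$ with no implied constant. If $\beta=q^{-d}$, this gives $V\ll q^{-\lceil d/n\rceil}$. The integral is then at most
\[
1+O\Big(\sum_{d\geq1}d^nq^{-\lceil d/n\rceil}\Big)=1+O(1/q).\qedhere
\]
\end{proof}

Let $dx=|\det x|^{-n}\prod dx_{ij}$ on $\GL_n(K_v)$. For finite $v$, let $d^*x$ and $\Orb(\theta,\phi)$ denote $dx$ and $\int\phi\,d\mu_\theta$, each divided by the volume $\prod_{i\leq n}(1-q^{-i})$ of $\GL_n(\OK)$. For infinite $v$ we use the same notation without dividing.

If $\theta_0$ is a companion matrix, then $x\mapsto(x\theta_0x^{-1},xe_1)$ is an isomorphism $\GL_n\to\YY$. Comparing volume forms as in the proof above gives
\begin{equation}\label{eq:cyclic}
\Orb(\theta_0,\phi)=\kappa_v\int_{\|xe_1\|\leq1}\phi(x\theta_0x^{-1})\,|\det x|\,d^*x,
\end{equation}
where $\kappa_v\asymp1$, and $\kappa_v=1$ outside a fixed finite set of places.

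Suppose that $v$ is finite, that $\theta_0$ is integral, and that $\phi=\one_{M_n(\OK)}$. The integral in \eqref{eq:cyclic} is then $\sum_L[L:\OK[\theta_0]]^{-1}$, summed over the $\theta_0$-stable lattices $L\supset\OK[\theta_0]$ in $K_v[\theta_0]$. If the characteristic polynomial is squarefree modulo $\pid$, with irreducible factors of degrees $d_i$, then $\OK[\theta_0]$ is a product of unramified valuation rings. Writing $\rho$ for the number of linear factors, we get
\begin{equation}\label{eq:unramified}
\Orb(\theta_0,\one_{M_n(\OK)})=\kappa_v\prod_i(1-q^{-d_i})^{-1}\leq1+\rho/q+O(q^{-2}).
\end{equation}

We now bring in two denominators $\m,\n\in I_K$, and put $Q=\Nm(\m\n)$. At a prime $\pid$, let $a$ and $b$ be local generators of $\m$ and $\n$, and put $Q_\pid=|ab|^{-1}$. For $\delta\in\SL_n(K_\pid)$, define
\[
\phi_\pid(\delta)=\#\{y\in\GL_n(\OK)\backslash\GL_n(K_\pid): |\det y|=1,\ ay\in M_n(\OK),\ by\delta\in M_n(\OK)\}.
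\]
This function is invariant under conjugation by $\GL_n(\OK)$.

If $f=\sum f_it^i$ is the characteristic polynomial of $\delta$, put
\[
f^*(t)=\sum_if_ia^ib^{n-i}t^i,
\]
which we also regard as a binary form of degree $n$. If $\phi_\pid(\delta)\neq0$, then $f^*$ is a unit times $\det(t\,ay-by\delta)$, and so has integral coefficients. Let $c_\pid(f)$ be the least valuation of those coefficients. If the reduction of the binary form $f^*$ is non-zero and squarefree, let $\rho_\pid(f)$ be its number of zeros in $\mathbb P^1(\F_q)$. Otherwise let $\rho_\pid(f)=C_0$.

\begin{lemma}\label{lem:hecke}
If $C_0$ is large enough, then whenever $f^*$ is integral we have
\[
\Orb(\delta,\phi_\pid)\leq|J(\delta)|^{1/2}\,Q_\pid^h\,(c_\pid(f)+1)^{C_0}\left(1+\frac{\rho_\pid(f)}q\right)\left(1+\frac{C_0}{q^2}\right),
\]
where $J(\delta)$ is the determinant of left multiplication by $\delta$ on $M_n/\zz$.
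\end{lemma}

\begin{proof}
Put $c=c_\pid(f)$ and $\theta=(b/a)\delta$, so that $f^*=a^n\det(t-\theta)$. If $L=x^{-1}\OK^n$, then $\phi_\pid(x\delta x^{-1})$ is the number of lattices $L'\supset L+\theta L$ with $[L':L]=|a|^{-n}$.

We first replace $\theta$ by a matrix with integral eigenvalues. Choose $u\in\OK$ with $|f^*(u)|=q^{-c'}$, where $c'=c$ if $q>n$. For the finitely many other primes, Lagrange interpolation gives $c'=c+O(1)$. By Gauss's lemma, the eigenvalues $\alpha$ of $\theta$, listed with multiplicity, satisfy
\begin{equation}\label{eq:gauss}
\prod_\alpha\max(1,|\alpha|)=q^{-c}|a|^{-n},\qquad\prod_\alpha|\alpha|=|b/a|^n.
\end{equation}
Since $|\alpha-u|\leq\max(1,|\alpha|)$ for each $\alpha$, the two sides of this inequality are equal when $q>n$, and comparable in every case. So $\theta'=e(\theta-u)^{-1}$ has integral eigenvalues for some $e\in\OK$ with $|e|\asymp1$, and we take $e=1$ when $q>n$. The lattice $L''=(\theta-u)^{-1}L'$ satisfies
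\begin{equation}\label{eq:pairs}
L''\supset L+\theta'L,\qquad[L'':L]=q^{c'}.
\end{equation}

The matrices $\delta,\theta,\theta'$ have the same centraliser, so we can compare their measures on $\GL_n/\zz^\times$. From the definition, $\mu_{\beta\theta+\beta'}=|\beta|^D\mu_\theta$ for scalars $\beta\neq0$ and $\beta'$. We also have
\[
\tr(\theta^{-1}[X,X'])=-\tr(\theta[\theta^{-1}X\theta^{-1},X']).
\]
Left and right multiplication by $\theta$ have the same determinant on $M_n/\zz$, so $\mu_{\theta^{-1}}=|J(\theta)|^{-1}\mu_\theta$. Applying this to $\theta-u$, we find
\[
\mu_\delta=|J(\delta)|^{1/2}\,\frac{|J(\theta-u)|}{|J(\theta)|^{1/2}}\,|e|^{-D}\mu_{\theta'}.
\]
An eigenvalue of $\theta$ of multiplicity $m$ has multiplicity $nm$ on $M_n$ and at least $m$ on $\zz$. Hence, by \eqref{eq:gauss},
\begin{equation}\label{eq:jacobian}
\frac{|J(\theta-u)|}{|J(\theta)|^{1/2}}\leq\prod_\alpha\left(\frac{\max(1,|\alpha|)}{|\alpha|^{1/2}}\right)^{n-1}=q^{-(n-1)c}Q_\pid^h.
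\end{equation}

If $q>n$ and $c=0$, then \eqref{eq:pairs} says that $L''=L$ is $\theta'$-stable. The characteristic polynomial of $\theta'$ is obtained from $f^*$ by a substitution in $\GL_2(\OK)$, up to a unit. In this case the lemma follows from \eqref{eq:unramified} and Lemma \ref{lem:volume}.

In general, consider the map sending a pair $(L,L'')$ as in \eqref{eq:pairs} to the stable lattice $\OK[\theta']L$. We bound its fibres. Put $L_i=L+\theta'L+\dots+\theta'^iL$, so that $L_{n-1}=L_n=\OK[\theta']L$, and write $[L_i:L_{i-1}]=q^{c_i}$. The map $\theta':L_i\to L_{i+1}/L_i$ is onto. Its kernel $L_i\cap\theta'^{-1}L_i$ is determined by $L_i$, and contains $L_{i-1}$ with index $q^{c_i-c_{i+1}}$. Also $L''$ contains $L_1$ with index $q^{c'-c_1}$. By \eqref{eq:sublattices}, each sequence $c'\geq c_1\geq\dots\geq c_n=0$ therefore accounts for $O(q^{(n-1)c'})$ pairs in a fibre. So the fibres have size $O((c+1)^{n-1}q^{(n-1)c})$.

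The orbital integral counting pairs is a sum over $\zz^\times$-orbits of pairs, each weighted by the reciprocal of the volume of its stabiliser. The same holds for stable lattices, and our map is $\zz^\times$-equivariant. So the first integral is at most the largest size of a fibre times $\Orb(\theta',\one_{M_n(\OK)})$. With \eqref{eq:jacobian} and Lemma \ref{lem:volume}, this gives
\[
\Orb(\delta,\phi_\pid)\ll|J(\delta)|^{1/2}Q_\pid^h(c+1)^{n-1},
\]
which suffices when $c\geq1$ or $q\leq n$.
\end{proof}

\section{Rational points in a conjugacy class}\label{sec:class}

We keep $\m$, $\n$ and $Q$ as above, and assume that $Q\geq3$. Let $0<r_v\leq10$ for $v\in\Sigma$, and put $R=|r|$. For a $\GL_n(K)$-conjugacy class $\CC\subset\SL_n(K)$, define
\[
N(\CC)=\sum_{\delta\in\CC\cap B(r)}\ \prod_\pid\phi_\pid(\delta).
\]
For a monic polynomial $g=\sum a_it^i\in K[t]$ of degree $k$, define the fractional ideal
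\[
\cid(g)=\sum_ia_i\m^i\n^{k-i}.
\]
By Gauss's lemma, $\cid$ is multiplicative. If $N(\CC)\neq0$ and $f$ is the characteristic polynomial of $\CC$, then $\cid(f)=\prod\pid^{c_\pid(f)}$ is integral and divides $\m^n$.

\begin{lemma}\label{lem:class}
Suppose that $N(\CC)\neq0$. If $\CC$ is cyclic, then
\begin{equation}\label{eq:classcyclic}
N(\CC)\ll\frac{(QR)^h}{\log Q}\,\tau(\cid(f))^{C_0}\prod_{\Nm(\pid)\leq Q}\left(1+\frac{\rho_\pid(f)}{\Nm(\pid)}\right).
\end{equation}
In general, if $\CC$ has dimension $2D$, then for every $\eps>0$ we have
\begin{equation}\label{eq:classgeneral}
N(\CC)\ll_\eps Q^{h+\eps}R^D.
\end{equation}
\end{lemma}

The use of a cyclic vector below is modelled on the unfolding of Jacquet and Zagier (\cite{JZ}). See \cite{Yun} for the relation between orbital integrals and zeta functions of orders.

\begin{proof}
Let $\delta_0$ be the rational canonical form of $\CC$. Fix a compact neighbourhood $U_\infty$ of the identity in the group of $x\in\prod_{v\in\Sigma}\GL_n(K_v)$ with $\prod_v|\det x_v|=1$, and put $U=U_\infty\times\prod_\pid\GL_n(\OK_\pid)$. We take $U_\infty$ so small that its elements and their inverses have norm at most $2$, and the sets $Ux$ with $x\in\GL_n(K)$ are disjoint.

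For $v\in\Sigma$, let $\phi_v$ be the indicator function of $\{Y:\|Y-1\|\leq Cr_v\}$, with $C$ so large that this set contains all $U$-conjugates of $B_v(r_v)$. Applying Lemma \ref{lem:volume} to $(\delta_0-1)/(Cr_v)$ gives
\begin{equation}\label{eq:arch}
\prod_{v\in\Sigma}\Orb(\delta_0,\phi_v)\ll R^D.
\end{equation}

Suppose first that $\CC$ is cyclic, so that $J(\delta_0)=(\det\delta_0)^{n-1}=1$. Put $s=1+1/\log Q$, and for every place $v$ put
\[
Z_v(s)=\int_{\|xe_1\|\leq1}\phi_v(x\delta_0x^{-1})\,|\det x|^s\,d^*x.
\]
Regard $\prod_vZ_v(s)$ as an integral over the adelic points of $\GL_n$. We restrict it to the elements $y^{-1}ux$, where $u\in U$, $x\in\GL_n(K)$, and $y>0$ is a scalar at the infinite places. These elements are all distinct.

The map $x\mapsto(x\delta_0x^{-1},xe_1)$ is a bijection from $\GL_n(K)$ to the pairs $(\delta,\xi)$ with $\delta\in\CC$ and $\xi$ a cyclic vector for $\delta$. The non-cyclic vectors lie on a hypersurface of degree $n$. So for $y$ larger than a constant $y_0$, each $\delta$ has $\gg y^{n[K:\Q]}$ cyclic vectors in $\OK_K^n$ of norm at most $y/2$ at every infinite place. Therefore
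\[
\prod_vZ_v(s)\gg N(\CC)\int_{y_0}^\infty y^{-n[K:\Q](s-1)}\frac{dy}y\gg N(\CC)\log Q.
\]

We now bound the local factors. The columns of $x$ are $Y^i\xi$ for $0\leq i<n$, where $Y=x\delta_0x^{-1}$ and $\xi=xe_1$. For $v\in\Sigma$ they are bounded, so $Z_v(s)\ll Z_v(1)$. On the support of $\phi_\pid$ we have $\|Y\|\leq Q_\pid^n$, so
\[
Z_\pid(s)\leq Q_\pid^{nh(s-1)}Z_\pid(1),\qquad\text{and}\qquad\prod_\pid Q_\pid^{nh(s-1)}\ll1.
\]
If $\Nm(\pid)>Q$, then only integral $x$ contribute, and $\GL_n(\OK)$ contributes $1$. By \eqref{eq:cyclic} and Lemma \ref{lem:hecke},
\[
Z_\pid(s)\leq1+q^{1-s}(Z_\pid(1)-1)\leq1+O(q^{-s}),
\]
and the product of these factors is bounded. At the remaining places we bound $Z_v(1)$ by \eqref{eq:cyclic}, \eqref{eq:arch} and Lemma \ref{lem:hecke}. This proves \eqref{eq:classcyclic}.

Now let $\CC$ be arbitrary, and let $\zz$ be the centraliser of $\delta_0$. Let $\ell(z)$ be the determinant of left multiplication by $z$ on $\zz$. There is a translation-invariant volume form $dz$ on $\zz$, defined over $K$, such that at every place $dx$ is the product of $\mu_{\delta_0}$ and the Haar measure $dz/|\ell(z)|$ on $\zz^\times$. Put $T_v=1$ for finite $v$ and $T_v=T$ for infinite $v$, where $T$ is a large fixed power of $Q$. Define
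\[
V_v(x)=\vol\{z\in\zz_v:\|xz\|\leq T_v\},\qquad w_v(x)=\frac{\one(\|x\|\leq T_v)}{V_v(x)}.
\]
Since $V_v(xz)=V_v(x)/|\ell(z)|$, we have $\int w_v(xz)\,dz/|\ell(z)|=1$. Hence
\begin{equation}\label{eq:weight}
\int\phi_v(x\delta_0x^{-1})w_v(x)\,d^*x=\Orb(\delta_0,\phi_v).
\end{equation}

Let $\delta=x\delta_0x^{-1}$ contribute to $N(\CC)$, with $x\in\GL_n(K)$. By the product formula, $V=\prod_vV_v(x)$ depends only on $\delta$. Up to a constant, it is the volume of the ball of radius $T$ in $x\zz\otimes_\Q\R$ divided by the covolume of the lattice
\[
x\zz\cap M_n(\OK_K)=\{x'\in M_n(\OK_K):\delta x'=x'\delta_0\}.
\]
The entries of $\delta$ and $\delta_0$ are bounded at infinity, and their denominators divide a fixed power of $\m\n$. By Cramer's rule, this lattice contains a spanning set of the ambient space consisting of vectors of size $Q^{O(1)}$. On that space $\det$ is a non-zero polynomial of degree $n$. So, for our choice of $T$, the ball contains $\gg V$ invertible lattice points. In other words, the sum of $\prod_vw_v(x)$ over all $x\in\GL_n(K)$ with $x\delta_0x^{-1}=\delta$ is $\gg1$.

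For each $x$ contributing to this sum, $\det x$ is a non-zero integer of norm $Q^{O(1)}$. Thus $x\in\GL_n(\OK_\pid)$ when $\Nm(\pid)>Q^{C}$. If $C$ is large enough, we also have $V_\pid(x)=\vol(\zz_\pid\cap M_n(\OK_\pid))=1$ for those $\pid$. This is because $\zz$ and $dz$ are obtained from $\delta_0$ by linear algebra, and so have height $Q^{O(1)}$.

Replacing $x$ by an element of $Ux$, and $T$ by $2T$, decreases $\prod_vw_v(x)$ by at most a constant factor. Integrating over the disjoint sets $Ux$ and using \eqref{eq:weight}, we get
\[
N(\CC)\ll\prod_{v\in\Sigma}\Orb(\delta_0,\phi_v)\prod_{\Nm(\pid)\leq Q^{C}}\Orb(\delta_0,\phi_\pid).
\]
The number $J(\delta_0)\in K^\times$ is a product of at most $n^2$ eigenvalues of $\delta_0$. It is a unit at primes not dividing $\m\n$, and has size $\asymp1$ at infinite places. So $\prod_\pid|J(\delta_0)|_\pid\asymp1$. Now \eqref{eq:arch} and Lemma \ref{lem:hecke} give
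\[
N(\CC)\ll R^DQ^h\tau(\m^n)^{C_0}(\log Q)^{O(1)},
\]
which proves \eqref{eq:classgeneral}.
\end{proof}

\section{Overlap estimates}\label{sec:overlap}

From now on $n\geq3$ and $\eta=1/(4n^2)$. Define a function on $\Gamma\backslash G$ by
\[
F_{\n,r}(g)=\#\{\gamma\in S(\n):g\in\gamma B(r)\}.
\]
Its integral is $\Phi(\n)\lambda(B(r))$. We call $(\n,r)$ \emph{admissible} if $r_v\leq5$ for all $v$ and $|r|\geq\Nm(\n)^{-1+\eta}$. The aim of this section is the following bound for inner products in $L^2(\Gamma\backslash G)$.

\begin{lemma}\label{lem:overlap}
If $(\m,r')$ and $(\n,r'')$ are admissible, then
\[
\langle F_{\m,r'},F_{\n,r''}\rangle\ll\int F_{\m,r'}\int F_{\n,r''}+\one_{\m=\n}\int F_{\m,r'}.
\]
\end{lemma}

Put $r=r'+r''$, $R=|r|$, $Q=\Nm(\m\n)$ and $A=QR^2$. Admissibility for the ideal of smaller norm gives
\begin{equation}\label{eq:A}
A\geq Q^\eta.
\end{equation}
Call a monic polynomial over $K$ \emph{close} if, for every $v\in\Sigma$, its roots lie within $Cr_v$ of $1$. We choose $C$ so that the characteristic polynomial of every element of $\SL_n(K)\cap B(r)$ is close. Put
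\[
\Lambda_k=\bigoplus_{i=1}^{k-1}\m^{-i}\n^{-(k-i)}t^i.
\]

\begin{lemma}\label{lem:polys}
Let $1\leq k\leq n$, and let $\aid$ be a fractional ideal. The number of close polynomials of degree $k$ in any translate of $\aid\Lambda_k$ is
\[
\ll\max\left(1,\frac A{\Nm(\aid)}\right)^{k-1}(QR)^{(k-1)(k-2)/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $k\geq2$. In the difference of two such polynomials, the coefficient of $(t-1)^i$ is $O(r_v^{k-i})$ at each $v\in\Sigma$. Since $r_v\ll1$, the difference can be written as
\[
t\sum_{i=0}^{k-2}e_i(t-1)^i\qquad\text{with}\qquad\|e_i\|_v\ll r_v^{k-i}.
\]
Enlarge this box by the factor $y\geq 1$ defined by $y^{[K:\Q]}=\max(1,\Nm(\aid)/A)$.

By Minkowski's theorem, there is a non-zero $a\in\aid(\m\n)^{-1}$ with $\|a\|_v\ll yr_v^2$ for all $v$. As $R\max(\Nm(\m),\Nm(\n))\geq A^{1/2}\geq1$, there is also a non-zero $b$ in $\n^{-1}$ or in $\m^{-1}$ with $\|b\|_v\ll r_v$. Put $\ell=b$ in the first case and $\ell=bt$ in the second. The polynomials
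\[
at\,\ell^i(t-1)^{k-2-i}\qquad(0\leq i\leq k-2)
\]
belong to $\aid\Lambda_k$, are linearly independent over $K$, and lie in a constant multiple of the enlarged box. So the number of lattice points in the box is at most a constant times its volume divided by the covolume of $\aid\Lambda_k$. This quotient is
\[
\asymp\frac{y^{[K:\Q](k-1)}R^{2+3+\dots+k}}{\Nm(\aid)^{k-1}Q^{-k(k-1)/2}},
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
The inner product is the sum of $\lambda(\gamma B(r')\cap\gamma'B(r''))$ over the $\Gamma$-orbits of pairs $(\gamma,\gamma')\in S(\m)\times S(\n)$. A term vanishes unless $\delta=\gamma^{-1}\gamma'\in B(r)$. Each term is at most
\[
\lambda(B(\min(r',r'')))\ll\lambda(B(r'))\lambda(B(r''))R^{-(n^2-1)},
\]
where the minimum is taken at each place.

If $\delta$ is scalar, then it is a root of unity and $\m=\n$. These pairs contribute $O(\int F_{\m,r'})$. For any other $\delta$, the number of orbits is at most $\prod_\pid\phi_\pid(\delta)$, because $\Gamma\gamma$ is determined by the cosets $\GL_n(\OK_\pid)\gamma$. It therefore suffices to prove that
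\begin{equation}\label{eq:goal}
\sum_{\CC\text{ not scalar}}N(\CC)\ll\Phi(\m)\Phi(\n)R^{n^2-1}.
\end{equation}
If $Q$ is bounded, then so is the left side, and $R\gg1$ by \eqref{eq:A}. So we assume that $Q$ is large.

\medskip
\emph{Cyclic classes.} Such a class is determined by its characteristic polynomial $f$, which we may suppose to be close and to lie in $t^n+(-1)^n+\Lambda_n$. Put
\[
\mathcal M=A^{n-1}(QR)^{(n-1)(n-2)/2},\qquad\text{so that}\qquad(QR)^h\mathcal M=Q^{n(n-1)}R^{n^2-1}.
\]
By Lemma \ref{lem:polys}, if $\aid\in I_K$ and $\Nm(\aid)\leq A$, then each class modulo $\aid\Lambda_n$ contains $O(\mathcal M/\Nm(\aid)^{n-1})$ of our polynomials.

Let $z=Q^{\eta'}$, where $\eta'>0$ is a small constant. Since $\rho_\pid$ is bounded, restricting the product in \eqref{eq:classcyclic} to $\Nm(\pid)\leq z$ changes it by a bounded factor. Expand the restricted product as $\Pi=\sum_\did\rho_\did(f)/\Nm(\did)$, where $\did$ runs over squarefree products of such primes and $\rho_\did=\prod_{\pid\mid\did}\rho_\pid$. We have
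\[
\sum_\did\frac{\rho_\did(f)}{\Nm(\did)}\log\Nm(\did)\leq\Pi\sum_{\Nm(\pid)\leq z}\frac{\rho_\pid(f)\log\Nm(\pid)}{\Nm(\pid)}\ll\Pi\log z.
\]
By \eqref{eq:A}, if $\eta'$ is small enough then the terms with $\Nm(\did)\leq A^{1/2}$ make up at least half of $\Pi$. Hence the cyclic classes contribute
\begin{equation}\label{eq:expanded}
\ll\frac{(QR)^h}{\log Q}\sum_{\eid\mid\m^n}\ \sum_{\Nm(\did)\leq A^{1/2}}\frac{\tau(\eid)^{C_0}}{\Nm(\did)}\sum_{f:\ \eid\mid\cid(f)}\rho_\did(f).
\end{equation}

The condition $\eid\mid\cid(f)$ confines $f$ to one class modulo $\eid\Lambda_n$. If $\Nm(\eid)>A^{1/2}$, this class contains $O(\mathcal M/A)$ polynomials, by Lemma \ref{lem:polys}. So these $\eid$ contribute $O_\eps(Q^\eps\mathcal M/A)=O(\mathcal M)$ to the triple sum.

For the other $\eid$, the summand depends only on $f$ modulo $\did\eid\Lambda_n$, and $\Nm(\did\eid)\leq A$. The inner sum is therefore $O(\mathcal M)$ times its mean over residue classes. By the Chinese remainder theorem, the triple sum is
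\[
\ll\mathcal M\prod_\pid\mathbb E\left[\Big(\sum_{k=0}^{c_\pid}(k+1)^{C_0}\Big)\Big(1+\one_{q\leq z}\frac{\rho_\pid}q\Big)\right].
\]
In the expectation, the outer coefficients of $f^*$ are $a^n$ and $(-b)^n$, with $a,b$ local generators of $\m,\n$. The other $n-1$ coefficients are independent and uniform in $\OK_\pid$.

The probability that $c_\pid\geq k$ is at most $q^{-(n-1)k}\leq q^{-2k}$. For residue characteristic greater than $n$, the discriminant of the reduction of $f^*$ is a non-zero polynomial in the middle coefficients. Indeed, if $\bar a$ and $\bar b$ denote the reductions of the outer coefficients, then according to which of them vanish we have the squarefree binary forms
\[
\bar at^n+\bar b,\qquad\bar at^n+t,\qquad t^{n-1}+\bar b,\qquad t^{n-1}+t.
\]
So the reduction is squarefree with probability $1-O(1/q)$. Each element of $\F_q^\times$ is a zero with probability $1/q$. The point $\infty$ is a zero exactly when $\pid\mid\m$, and $0$ is a zero exactly when $\pid\mid\n$. The expectation is thus at most
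\[
1+\frac{\one_{q\leq z}+\one_{\pid\mid\m}+\one_{\pid\mid\n}}q+O(q^{-2}).
\]
By Mertens' theorem and \eqref{eq:Phi}, the expression \eqref{eq:expanded} is $O(\Phi(\m)\Phi(\n)R^{n^2-1})$.

\medskip
\emph{The other classes.} Fix a type $(k_j)$ which is neither cyclic nor scalar, and let $j$ range over the indices with $k_j\geq1$. We count the tuples $(g_j)$ for which $N(\CC)\neq0$. Each $g_j$ is close. The ideals
\[
\m^{k_j}\cid(g_j)^{-1}\qquad\text{and}\qquad g_j(0)\n^{k_j}\cid(g_j)^{-1}
\]
are integral. Since $\prod\cid(g_j)^j=\cid(f)$ is integral, they divide $\m^n$ and $\n^n$ respectively. Moreover $g_j(0)$ has size $\asymp1$ at every infinite place, so the ideal it generates determines it up to $O(1)$ choices. Hence there are $O_\eps(Q^\eps)$ possibilities for all the $\cid(g_j)$ and $g_j(0)$. The numbers $\kappa_j=1/\Nm(\cid(g_j))$ satisfy
\begin{equation}\label{eq:kappa}
\kappa_j\gg Q^{-k_j/2},\qquad\prod_j\kappa_j^j\leq1.
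\end{equation}
Once these choices are made, $g_j$ lies in a fixed translate of $\cid(g_j)\Lambda_{k_j}$. By Lemma \ref{lem:polys}, the number of tuples is then
\begin{equation}\label{eq:tuples}
\ll\prod_j\big(A\max(1,\kappa_j)\big)^{k_j-1}(QR)^{(k_j-1)(k_j-2)/2}.
\end{equation}

Among the indices with $\kappa_j>1$, let $j_0$ be one with $k_j$ largest. If there is no such index, choose $j_0$ arbitrarily. Put $k=k_{j_0}$ and $m=j_0k$. In either case \eqref{eq:kappa} gives
\[
\prod_j\max(1,\kappa_j)^{k_j-1}\leq\Big(\prod_{\kappa_j>1}\kappa_j^j\Big)^{k-1}\ll Q^{(k-1)(n-m)/2}.
\]
Substituting $Q=A/R^2$, we see that \eqref{eq:tuples} is $O(A^{E_1}R^{-E_2})$, where
\[
E_1=\sum_j\binom{k_j}2+\frac{(k-1)(n-m)}2,\qquad E_2=\sum_j\binom{k_j-1}2+(k-1)(n-m).
\]
On the other hand, \eqref{eq:dim} and $n=\sum_jjk_j$ give
\[
D\geq m(n-m)+\sum_jj^2\binom{k_j}2.
\]
So $E_1\leq D\leq h-1$. We also have $D-E_2\geq n-1$. Indeed, if $m<n$ then
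\[
D-E_2\geq(m-k+1)(n-m)+k-1\geq n-1.
\]
If $m=n$, then $k\geq2$ because the type is not scalar, and
\[
D-E_2\geq(j_0^2-1)\binom k2+k-1\geq(j_0-1)k+k-1=n-1.
\]

Since $A\geq1$ and $R\ll1$, the bound \eqref{eq:classgeneral} shows that this type contributes
\[
\ll_\eps Q^{h+2\eps}A^{h-1}R^{n-1}=\frac{Q^{2\eps}}A\,Q^{n(n-1)}R^{n^2-1}.
\]
Taking $\eps=\eta/2$ and using \eqref{eq:A}, we obtain \eqref{eq:goal}.
\end{proof}

\section{Proving Theorem \ref{thm:main}}\label{sec:mainproof}

Lemma \ref{lem:overlap} already yields a set of positive measure. To obtain full measure and an asymptotic formula, we use the invariance of $S(\n)$ under \emph{right} multiplication by $\Gamma$. Fix a place $v_0\in\Sigma$, and write $(\pi(\sigma)F)(g)=F(g\sigma)$ for $F\in L^2(\Gamma\backslash G)$.

\begin{lemma}\label{lem:average}
For every small $\eps>0$, there is a finitely supported symmetric probability measure $\nu$ on $\Gamma$ such that $\pi(\nu)$ has norm at most $\eps$ on the functions of mean zero, and such that for all $\sigma$ in its support and all $t>0$ we have
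\[
\sigma B_{v_0}(t)\sigma^{-1}\subset B_{v_0}(\eps^{-C_1}t),\qquad\sigma B_v(t)\sigma^{-1}\subset B_v((1+\eps)t)\quad(v\neq v_0).
\]
\end{lemma}

\begin{proof}
We use Nevo's tensor power argument (\cite{Nevo}). Let $\pi_0$ be the restriction of $\pi$ to the functions of mean zero. Since $\Gamma$ is an irreducible lattice, no $G_v$ has a non-zero invariant vector in $\pi_0$.

For $n\geq3$, in any unitary representation of $G_v$ without invariant vectors, the matrix coefficients of unit vectors that are finite under the maximal compact subgroup are $O(\|g\|^{-c})$. Here $c>0$ is fixed, and the implied constant depends only on the dimensions spanned by the translates of the vectors under that subgroup (\cite{Oh}). Applying this at every $v\in\Sigma$, we find a fixed even integer $e$ such that $\pi_0^{\otimes e}$ has square-integrable coefficients on a dense subspace. So $\pi_0^{\otimes e}$ is weakly contained in the regular representation of $G$ (\cite{CHH}), whose restriction to $\Gamma$ is a multiple of $\ell^2(\Gamma)$. For a real unit vector $F$, Jensen's inequality gives
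\[
\|\pi_0(\nu)F\|^{2e}\leq\iint\langle\pi_0(\sigma)F,\pi_0(\sigma')F\rangle^e\,d\nu(\sigma)\,d\nu(\sigma')=\|\pi_0^{\otimes e}(\nu)F^{\otimes e}\|^2.
\]
It is therefore enough that $\nu$ should have norm at most $\eps^e$ on $\ell^2(\Gamma)$.

Let $m=\lceil4\eps^{-2e}\rceil$. By Minkowski's theorem there is $a\in\OK_K$ with $\|a\|_v\leq\eps^2/m^2$ for $v\neq v_0$ and $2\leq\|a\|_{v_0}\leq\eps^{-O(1)}$. (If $\Sigma=\{v_0\}$, take $a=2$.) By the ping-pong lemma, the elementary matrices $u_1=1+aE_{12}$ and $u_2=1+aE_{21}$ generate a free group of rank two. So the elements $\sigma_i=u_1^iu_2u_1^{-i}$, for $1\leq i\leq m$, freely generate a subgroup.

Let $\nu$ be the uniform measure on the $\sigma_i^{\pm1}$. By Kesten's theorem (\cite{Kesten}), its norm on $\ell^2(\Gamma)$ is $\sqrt{2m-1}/m\leq\eps^e$. Finally, $\sigma_i^{\pm1}$ has norm $\eps^{-O(1)}$ at $v_0$, and equals $1+O(\eps^2)$ at the other places. Conjugation by $\sigma$ has Lipschitz constant $\|\operatorname{Ad}\sigma\|$, so the inclusions follow.
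\end{proof}

\begin{lemma}\label{lem:mean}
There is a constant $c_0>0$ with the following property. If $\mathcal I\subset I_K$ is finite and $W=\sum_{\n\in\mathcal I}\Phi(\n)\Psi(\n)\geq1$, then
\[
\int_{\Gamma\backslash G}\Big|\sum_{\n\in\mathcal I}F_{\n,\PSI(\n)}-W\Big|\,d\lambda\ll W^{1-c_0}.
\]
\end{lemma}

\begin{proof}
We may assume that $W$ is large. Put $\eps=W^{-c_1}$, where $c_1>0$ is a small constant. By the Bishop--Gromov inequality, multiplying a bounded radius by $1+O(\eps)$ multiplies the volume of a ball in $G_v$ by $1+O(\eps)$.

We begin with three reductions. First, discard the ideals with $\Nm(\n)\leq W^{1/(2n^2)}$. By \eqref{eq:Phi}, their total weight is $O(W^{1/2})$. Second, discard those with $|\PSI(\n)|<\Nm(\n)^{-1+2\eta}$. Since $n\geq3$, these satisfy $\Phi(\n)\Psi(\n)\ll\Nm(\n)^{-3/2}$, so their total weight is $O(1)$. Third, round each remaining $\psi_{v_0}(\n)$ down to an integral power $t_\n$ of $1+\eps$. These changes affect the integral by $O(W^{1/2}+\eps W)$.

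For the remaining ideals and the rounded radii, write $F_\n=F_{\n,\PSI(\n)}$ and $w_\n=\int F_\n$. For a set $I$ of these ideals, write $F_I=\sum_{\n\in I}F_\n$, and use the same convention for other quantities. If $c_1$ is small enough, the first two reductions make every pair $(\n,r)$ below admissible.

Let $r(\n)$ have component $\eps^{C_1+1}t_\n$ at $v_0$, and components $(1+\eps)\psi_v(\n)$ elsewhere. Put
\[
F'_\n=\frac{\vol B_{v_0}(t_\n)}{\vol B_{v_0}(\eps^{C_1+1}t_\n)}\,F_{\n,r(\n)},\qquad F''_\n=\pi(\nu)F'_\n.
\]
Both functions have integral $w'_\n=(1+O(\eps))w_\n$. Lemma \ref{lem:overlap} gives $\|F'_I\|_2^2\ll w_I^2+\eps^{-C_2}w_I$, and then Lemma \ref{lem:average} gives
\begin{equation}\label{eq:flat}
\|F''_I-w'_I\|_2\ll\eps w_I+\eps^{-C_2}W^{1/2}.
\end{equation}

To compare $F_\n$ with $F''_\n$, define
\[
(M_tF)(g)=\frac1{\vol B_{v_0}(t)}\int_{B_{v_0}((1+\eps)t)}F(gb)\,db.
\]
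This operator is self-adjoint, preserves positivity, has norm $1+O(\eps)$, and multiplies integrals by $1+O(\eps)$. Since $S(\n)\sigma=S(\n)$, we have
\[
F_{\n,r}(g\sigma)=\#\{\gamma\in S(\n):\gamma^{-1}g\in\sigma B(r)\sigma^{-1}\}.
\]
Take $r=r(\n)$ and $\sigma$ in the support of $\nu$. The $v_0$-component of $\sigma B(r)\sigma^{-1}$ lies in $B_{v_0}(\eps t_\n)$, and conjugation has not changed its volume. Every other component contains $B_v(\psi_v(\n))$. Also $xB_{v_0}((1+\eps)t_\n)$ contains $B_{v_0}(\eps t_\n)$ whenever $x\in B_{v_0}(t_\n)$. So each $\gamma$ counted by $F_\n(g)$ contributes $1$ to $M_{t_\n}F''_\n(g)$, and
\begin{equation}\label{eq:majorant}
F_\n\leq M_{t_\n}F''_\n.
\end{equation}

Let $I$ and $J$ be sets of ideals. Suppose that either $t_\m$ takes a single value $t$ on $I$, or $t_\m\leq\eps t_\n$ for all $\m\in I$ and $\n\in J$. We claim that
\begin{equation}\label{eq:good}
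\langle F_I,F_J\rangle\leq(1+O(\eps))w_Iw_J+O(\eps^{-C_2}W^{3/2}).
\end{equation}
In the first case, put $H=M_tF_J$. In the second, let $F^+_\n$ be $F_\n$ with $t_\n$ replaced by $(1+2\eps)t_\n$. Then $M_{t_\m}F_\n\leq(1+C\eps)F_\n^+$, and we put $H=(1+C\eps)F_J^+$. In both cases \eqref{eq:majorant} gives $\langle F_I,F_J\rangle\leq\langle F_I'',H\rangle$. We have $\int H=(1+O(\eps))w_J$, and Lemma \ref{lem:overlap} gives $\|H\|_2\ll w_J+W^{1/2}$. So \eqref{eq:good} follows from \eqref{eq:flat} and the Cauchy--Schwarz inequality.

Call the set of ideals with a given value of $t_\n$ a \emph{level}. List the non-empty levels in increasing order, and divide them greedily into consecutive blocks, each of which is a single level or has weight at most $\eps^3W$. Two adjacent blocks have total weight greater than $\eps^3W$, so there are $O(\eps^{-3})$ blocks.

The bound \eqref{eq:good} is symmetric in $I$ and $J$. It applies to two blocks if one of them is a single level. It also applies if their positions in the list differ by at least $\eps^{-2}$, since $(1+\eps)^{1/\eps^2}\geq1/\eps$. For the remaining pairs of blocks, the sum of $w_Iw_J$ is $O(\eps W^2)$. By Lemma \ref{lem:overlap}, these pairs contribute $O(\eps W^2+W)$. Adding up, we obtain
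\[
\Big\|\sum_\n(F_\n-w_\n)\Big\|_2^2=\Big\|\sum_\n F_\n\Big\|_2^2-\Big(\sum_\n w_\n\Big)^2\ll\eps W^2+\eps^{-C_2-6}W^{3/2}.
\]
For small $c_1$ this is $O(W^{2-c_1})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $\mathcal N(\cdot,X)$ is left $\Gamma$-invariant, is non-decreasing in $X$, and has integral $W(X)$. If $W(X)$ is bounded, the result follows by monotone convergence.

Suppose that $W(X)\to\infty$, and put $\beta=4/c_0$. For each $k\in\N$, consider the integers $X$ with $k^\beta<W(X)\leq(k+1)^\beta$. When there are any, let $X_k^-$ be the least and $X_k^+$ the greatest. By Lemma \ref{lem:mean}, the set of $g\in\Gamma\backslash G$ with
\[
|\mathcal N(g,X_k^\pm)-W(X_k^\pm)|>W(X_k^\pm)^{1-c_0/2}
\]
has measure $O(k^{-2})$. By the Borel--Cantelli lemma, almost every $g$ lies in only finitely many of these sets.

Every large integer $X$ lies in one of the intervals $[X_k^-,X_k^+]$. On that interval $W$ varies by $O(k^{\beta-1})=O(W(X)^{1-c_0/4})$. Since $\mathcal N(g,X)$ is monotonic in $X$, the theorem follows with $c=c_0/4$.
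\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
Put $r_q=\psi(q)/q$. By \eqref{eq:Phi}, we have
\[
\Phi(q)r_q^{n^2-1}\asymp\frac{\psi(q)^{n^2-1}}{q^{n-2}\varphi(q)}.
\]
The convergence of this series is unaffected by multiplying $r_q$ by a constant, or by truncating it at a positive constant. On compact sets, the matrix norm and the Riemannian distance are comparable. So the first assertion follows from Theorem \ref{thm:main}.

A compact set contains $O(\Phi(q))$ points of denominator $q$, so the natural cover gives the convergence case for Hausdorff measure. In the divergence case we may assume that $r_q\to0$, since otherwise the set has full measure. Fix a small closed ball in $\SL_n(\R)$ and a small constant $\kappa>0$. By Theorem \ref{thm:main}, the balls of radius $(\kappa r_q)^{s/(n^2-1)}$ about its rational points cover almost every point of it infinitely often. The mass transference principle (\cite[Theorem 3]{BV}) shows that the limsup set of the balls of radius $\kappa r_q$ has infinite Hausdorff $s$-measure.
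\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:p}]
Apply Lemma \ref{lem:mean} to the single ideal $(p^k)$, with radius $k^Cp^{-kn/(n+1)}$. By \eqref{eq:Phi} we have $W\asymp k^{C(n^2-1)}$. The set of $g\in\Gamma\backslash G$ with no approximation of denominator $p^k$ has measure $O(W^{-c_0})$, which is summable over $k$ if $C$ is large. So the first assertion follows from the Borel--Cantelli lemma. For any exponent larger than $n/(n+1)$, the series in Theorem \ref{thm:main} converges.
\end{proof}

\end{document}
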